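# Non-mean-field quantum criticality of the spin-boson model for all 1/2 < s < 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** An exact representation by walks and clusters is used to study the localization transition of the sub-Ohmic spin-boson model. For every bath exponent $1/2<s<1$ and every tunneling amplitude, we prove that there is a $\kappa>0$ such that $M\ge c(\alpha-\alpha_c)^{1/2-\kappa}$ just above the critical coupling and $\chi\ge c(\alpha_c-\alpha)^{-1-\kappa}$ just below it. Thus $\beta<1/2$ and $\gamma>1$. The square-root law reported from multi-coherent-state calculations is excluded throughout this range. No variational ansatz or small parameter is involved.

## I. Introduction

A two-level system coupled to a continuum of oscillators is the basic model of quantum dissipation [1]. Its bath is described by a spectral function $J(\omega)\propto\alpha\omega^s$. For a sub-Ohmic bath, $s<1$, the spin localizes at a critical coupling $\alpha_c$. Near this point the magnetization and the susceptibility are expected to behave as $M\sim(\alpha-\alpha_c)^\beta$ and $\chi\sim(\alpha_c-\alpha)^{-\gamma}$.

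The quantum-to-classical correspondence predicts that the exponents leave their mean-field values $\beta=1/2$, $\gamma=1$ when $s>1/2$ [2]. Numerical renormalization, Monte Carlo and matrix-product calculations support this [3], as does a recent comparison of numerical methods with high-order expansions [4].

Variational studies have reached other conclusions. One coherent state per spin direction gives mean-field exponents [5]. With up to ten coherent states, Duan, He and Chen still found $\beta=1/2$ at $s=0.75$, and argued that this value holds for all $s<1$ [6]. Finitely many coherent states were later found to miss the critical correlations of the bath [7]. A squeezed ansatz that includes such correlations predicts $\beta=s/[2(1-s)]>1/2$ [8].

The existence of the transition is rigorously known [9]. For classical Ising chains one also knows the non-strict bounds $\beta\le1/2$ and $\gamma\ge1$ [10,11], with equality for $s<1/2$ [12]. Slade obtained a non-mean-field $\gamma$ for weakly coupled lattice $\varphi^4$ models when $2s-1$ is small and positive [13]. We know of no published proof of $\beta<1/2$ for the spin-boson model or the classical chain. Here we prove the following.

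**Theorem.** *Let $1/2<s<1$, and let the tunneling amplitude $\Delta>0$ be arbitrary. There are $\alpha_c\in(0,\infty)$ and $c,\kappa>0$ such that $M=0$ and $\chi<\infty$ for $\alpha<\alpha_c$, and, for $\alpha$ close to $\alpha_c$,*

$$M\ge c\,(\alpha-\alpha_c)^{1/2-\kappa}\quad(\alpha>\alpha_c),\qquad \chi\ge c\,(\alpha_c-\alpha)^{-1-\kappa}\quad(\alpha<\alpha_c).\tag{1}$$

The proof improves the Aizenman–Graham inequality [14] by a power of the length scale. Gaining a factor at each scale is an idea of Kesten and Zhang for planar percolation [15], and was used for the four-dimensional Ising model in Ref. [16]. Our comparison of two moments of an avoidance factor parallels the theory of random-walk intersection exponents [17]. The flow in the interaction range is borrowed from Hutchcroft's work on percolation [18].

Section II introduces the Hamiltonian and the known inequalities we need. Section III sets up the representation. The theorem is derived and discussed in Sec. IV, and Sec. V concludes.

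## II. Hamiltonian

With the cutoff frequency set to one, the model is

$$H=-\frac\Delta2\sigma_x+\sum_k\omega_kb_k^\dagger b_k+\frac{\sigma_z}2\sum_k\lambda_k(b_k^\dagger+b_k),$$

where $J(\omega)=\sum_k\lambda_k^2\delta(\omega-\omega_k)=2\alpha\omega^s\Theta(1-\omega)$. Let $E(h)$ be the bottom of the spectrum of $H-h\sigma_z$. The order parameter is $M=-E'(0^+)$, and $\chi$ is the linear response of $-E'(h)$ at $h=0$.

Define

$$K(t)=\frac\alpha2\int_0^1\omega^se^{-\omega|t|}d\omega\asymp(1+|t|)^{-1-s}.$$

A *domain* $D$ is a finite union of open intervals. On each component, let $\sigma_t=\pm1$ be an independent stationary process flipping at rate $\Delta/2$. For bounded $D$ put

$$Z_D=\mathbb E\exp\Big[\tfrac12\iint_{D^2}K(x-y)\sigma_x\sigma_y\,dx\,dy\Big],$$

and let $\langle\cdot\rangle_D$ be the corresponding average. The Feynman–Kac formula [9,19] states that $-E(h)-\Delta/2=\lim_T T^{-1}\ln Z_{(0,T)}$ when $h\int\sigma_t\,dt$ is added to the exponent.

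We write $\sigma_S=\prod_{x\in S}\sigma_x$, $G_D(x,y)=\langle\sigma_x\sigma_y\rangle_D$ and $\chi_D(x)=\int G_D(x,y)dy$. One-sided endpoints of $D$ are allowed as arguments, and correlations with an argument outside $D$ are set to zero. Unbounded domains are defined by monotone limits. The index $D=\mathbb R$ is omitted, so that $\chi=\int G(t)dt$.

After discretizing time, these measures are limits of Ising models with ferromagnetic pair interactions. They therefore inherit the following results.

**(a)** Correlations increase with $D$ and $K$ and decrease with $\Delta$. For $A\subset D$, the ratio $Z_{D\setminus A}/Z_D$ is at most one and decreases with $D$. Also $-E'(h)\le h\chi$ for $h>0$ [20].

**(b)** The Ursell functions, which are the joint cumulants of the spins, satisfy $(-1)^{n-1}U_{2n}\ge0$ [21]. These quantities increase with $K$ [22].

**(c)** If $X$ is the integral of $\sigma_t$ over a bounded interval, then $\langle e^{hX}\rangle=e^{bh^2}\prod_j(1+h^2/\zeta_j^2)$ with real $\zeta_j$ [23]. Its cumulants $c_4=-12\sum\zeta_j^{-4}$ and $c_6=240\sum\zeta_j^{-6}$ hence obey $c_6\le C|c_4|^{3/2}$.

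**(d)** $G(t)$ decreases with $|t|$ [24]. Since $K$ is a positive mixture of exponentials, the infrared bound holds [25]: with periodic boundary conditions, the Fourier transform of the two-point function is at most $1/[\hat K(0)-\hat K(k)]$ for $k\ne0$.

Here $\hat K(0)-\hat K(k)\ge c\alpha\min(1,|k|^s)$. Apply (d) to $\langle(\int_0^t\sigma)^2\rangle\ge t^2G(t)$, which is at most its periodic counterpart. As the period diverges, the zero mode contributes at most $t^2M^2$, by the exponential Chebyshev inequality and the definition of $M$. Thus

$$G(t)\le M^2+C\alpha^{-1}|t|^{s-1}\qquad(|t|\ge1).\tag{2}$$

For kernels $K^-\le K^+$ we also have

$$1/\chi[K^-]\le1/\chi[K^+]+\|K^+-K^-\|_1.\tag{3}$$

Indeed, along the linear interpolation in a bounded domain, $U_4\le0$ bounds the derivative of $\sup_x\chi_D(x)$ by $\|K^+-K^-\|_1$ times its square.

Set $\alpha_c=\sup\{\alpha:\chi<\infty\}$. By (a), $M=0$ below $\alpha_c$. By (3), $\alpha_c>0$. By (2) and $G(1)\ge e^{-\Delta}$, $\alpha_c<\infty$. Equation (3) also gives $\chi(\alpha)\uparrow\chi(\alpha_c)=\infty$ as $\alpha\uparrow\alpha_c$.

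## III. Walk and cluster representation

We use the continuous-time form [26] of random currents [10]. The formulas are first derived in bounded domains.

### A. Walks

Expand the exponential in $Z_D\langle\sigma_S\rangle_D$. Each term is a set of *bridges* $\{x,y\}$, with density $K(x-y)$ for each bridge. Mark the bridge ends and the *sources* $S$. Each component of $D$ must contain an even number of marks. The intervals between the first and second marks, the third and fourth, and so on, are called *odd*. They carry the weight $e^{-\Delta\,(\text{total odd length})}$.

The odd intervals and bridges form disjoint loops and walks, and the walks pair the sources. A *walk* $\pi$ is thus a sequence of disjoint oriented intervals joined by jumps. Summing over the rest of a configuration gives it the weight

$$\rho_D(\pi)=e^{-\Delta|\pi|}\Big(\prod_{\rm jumps}K\Big)\frac{Z_{D\setminus\pi}}{Z_D}.$$

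With sums over walks understood to include integration,

$$\langle\sigma_z\sigma_S\rangle_D=\sum_{a\in S}\sum_{\pi:z\to a}\rho_D(\pi)\langle\sigma_{S\setminus a}\rangle_{D\setminus\pi}.\tag{4}$$

In particular $\chi_D(z)$ is the total weight of walks from $z$. If $\pi'$ is appended to $\pi$ by a jump from $x$ to $y$, then

$$\rho_D(\pi\pi')=\rho_D(\pi)K(x-y)\rho_{D\setminus\pi}(\pi'),\qquad \rho_D(\pi)\ge\rho_{D'}(\pi)\quad(\pi\subset D\subset D').\tag{5}$$

The factor $K$ is absent if a walk is split inside one of its intervals.

By (4) and (a), $\langle\sigma_S\rangle$ is at most the Wick sum over pairings of $S$. For disjoint $S,S'$, the configurations with no walk from $S$ to $S'$ weigh at most $\langle\sigma_S\rangle\langle\sigma_{S'}\rangle$. Hence

$$0\le\langle\sigma_S\sigma_{S'}\rangle-\langle\sigma_S\rangle\langle\sigma_{S'}\rangle\le\sum_{\text{pairings linking }S\text{ to }S'}\ \prod G.\tag{6}$$

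Let $B_r(z)=(z-r,z+r)$ and $B_r=B_r(0)$. A walk leaves $B_r$ through a *link* $(x,y)$. This is either a jump from $x\in B_r$ to $y\notin B_r$, or a boundary point $x=y=\pm r$. Let $\nu_r$ give density $K(x-y)$ to the former and unit mass to each of the latter. Its total mass is at most $Cr^{1-s}$ for $r\ge1$. Splitting at the first exit gives Simon's inequality [27],

$$G(t)\le\int d\nu_r\,G(x)G(t-y)\qquad(|t|>r).\tag{7}$$

Now average $\nu_q$ over $q\in(\ell/2,\ell)$, with $\ell\ge1$. For $0<\eta<1$, the density of the inner point $x$ is at most

$$C\ell^{-s}\ \text{ for all links},\qquad C(\eta^{1-s}+\ell^{s-1})\ell^{-s}\ \text{ for links with }|y|<q+\eta\ell.\tag{8}$$

This follows from $\int K(t)\min(|t|,d)\,dt\le Cd^{1-s}$, the boundary points contributing $2/\ell$.

Let $F\ge0$ be a function of walks that does not increase when a walk is extended. For walks from a point $|z|<\ell/2$ and any interval $I$, splitting at the first exit from $B_q$ and averaging yields

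$$\sum_{\pi\subset I}\rho_DF\le(1+C\ell^{-s}S_I)\sum_{\pi\subset B_\ell}\rho_DF,\qquad S_I=\sup_y\int_IG(y-b)\,db.\tag{9}$$

### B. Clusters

Take two independent configurations, or *replicas*, on $D$ and $D\setminus A$, normalized by $Z_DZ_{D\setminus A}$. Unless stated otherwise, $A=\emptyset$. Count the second replica as even on $A$. Place Poisson *cuts* at rate $2\Delta$ wherever both replicas are even. An *open path* moves in $D$ without crossing cuts, and may use the bridges of either replica.

Given an open path from $x$ to $y$ avoiding $A$, reverse both parities along it and move each of its bridges to the other replica. This adds or removes the sources $x,y$ in both replicas. It preserves the weight, because the exponential factors, including that of the cuts, combine into

$$\exp\big(-2\Delta|D|+\Delta\,|\{\text{the two parities differ}\}|\big).$$

If the path is chosen using only the positions of cuts and bridges, this operation is an involution. We call it *switching*.

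Write $W_D^{ab}$ for the measure with sources $a,b$ in the first replica and none in the second. Its mass is $G_D(a,b)$. The *cluster* $Q$ is the set joined to $a$ by open paths. It contains the walk from $a$ to $b$. Its weight is

$$w(Q)\,\frac{Z_{D\setminus Q}}{Z_D}\,\frac{Z_{D\setminus(A\cup Q)}}{Z_{D\setminus A}},\tag{10}$$

where $w(Q)$ collects the factors of its own bridges, parities and cuts. Given $Q$, the remainder consists of two independent replicas off $Q$.

Switching gives

$$G_D(a,b)-G_{D\setminus A}(a,b)=W_D^{ab}[\text{every open path from $a$ to $b$ meets }A].\tag{11}$$

For $A=\emptyset$ it also gives

$$W_D^{ab}[y\in Q]=G_D(a,y)G_D(y,b),\tag{12}$$

$$W_D^{ab}[Q\text{ meets }B_r\text{ and }B_r^c]\le\int d\nu_r\,[G(a,x)G(y,b)+G(a,y)G(x,b)].\tag{13}$$

For (13), take the first link on an open path from $a$. If it is a bridge, delete it and regard its ends as sources of its replica. Then switch along the path from $a$ to the link.

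We shall use walks and clusters in unbounded domains only when $K$ has finite range and $G$ decays exponentially. Their individual weights converge monotonically, by (a). By (13), no weight escapes to infinity when the sources are fixed. The formulas therefore pass to the limit.

## IV. Results and discussions

### A. Correlations at finite range

Let $K_r(t)=\max\{K(t)-K(r),0\}$, and denote the corresponding quantities by $G_r$ and $\chi_r$. Suppose that the original model satisfies

$$M^2\le a_0L^{s-1},\qquad\chi\ge a_0L^s,\tag{14}$$

where $a_0$ is a small fixed constant and $L$ is large. Constants below may depend on $s$, on $a_0$, and on a compact set containing $(\alpha,\Delta)$. They do not depend on the length scales.

**Lemma 1.** *For $1\le r\le L$,*

$$G_r(t)\le C|t|^{s-1}e^{-c|t|/r},\qquad cr^s\le\chi_r\le Cr^s.$$

*Proof.* Use (7) with kernel $K_r$ and radius $\Lambda r$. The link measure has mass at most $Cr^{1-s}$ and is supported on $|x|\ge(\Lambda-1)r$, $|y|\le(\Lambda+1)r$. By (2),

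$$\int d\nu_{\Lambda r}\,G_r(x)\le C[a_0+(\Lambda-1)^{s-1}]\le\tfrac12$$

for small $a_0$ and large $\Lambda$. Iterating (7) and using (2) proves the upper bounds. The lower bound follows from (3), (14) and $\|K-K_r\|_1\le Cr^{-s}$. ∎

Let $V_r$ and $Y_r$ be the integrals of $|U_4|$ and $U_6$ over all arguments but one, for the kernel $K_r$. The next step is where $s>1/2$ is essential.

**Lemma 2.** *For $1\le r\le L$ we have $V_r\ge cr^{1+2s}$. For the kernel $K_L$,*

$$\int_{B_r^4}|U_4|\ge cr^{2+2s}.\tag{15}$$

*Proof.* We first bound the tails for $n=2,3$. Split $2n$ points at their largest gap, and suppose its length lies in $[d,2d]$. The cumulant is a polynomial in the moments, and vanishes if they factorize across the gap. By (6) it is bounded by a constant times the sum over pairings that cross the gap. All points lie within distance $10d$, so Lemma 1 bounds the integral by $Cd^{n-1}r^{ns}e^{-cd/r}$. Summing over dyadic $d$, with one argument fixed,

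$$\int_{\text{diameter}>\Lambda r}|U_{2n}|\le Ce^{-c\Lambda}r^{n-1+ns}\qquad(\Lambda\ge1).\tag{16}$$

Apply (c) to $B_{\Lambda r}$. With $U_6\ge0$ and (16), it gives

$$Y_r\le C(\Lambda r)^{1/2}V_r^{3/2}+Ce^{-c\Lambda}r^{2+3s}.$$

Put $g_r=V_r/r^{1+2s}$ and take $\Lambda=g_r^{-1/2}$. Then $Y_r/(r\chi_rV_r)\to0$ as $g_r\to0$, uniformly in $r$.

Since $\partial_rK_r(t)=|K'(r)|\mathbf 1_{|t|<r}$, differentiating the cumulants and using their signs gives

$$\partial_r\chi_r\le2r|K'(r)|\chi_r^2,\qquad\partial_rV_r\ge|K'(r)|\big(8r\chi_rV_r-\tfrac12Y_r\big).$$

Exponential decay justifies the differentiation. Choose $q<4$ with $qs>1+2s$, which is possible because $s>1/2$. There is then a $g_*>0$ such that

$$\partial_r\ln V_r\ge q\,\partial_r\ln\chi_r\qquad\text{whenever }g_r\le g_*.$$

On any interval $[r_1,r_2]$ where $g_r\le g_*$, Lemma 1 therefore gives $g_{r_2}\ge cg_{r_1}$. Also $g_1\ge c$, by comparison with $K=0$ in (b). By continuity, $g_r\ge c\min(g_1,g_*)$ throughout.

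For a large fixed $\Lambda$, (16) now gives $\int_{B_{\Lambda r}^4}|U_4|\ge cr^{2+2s}$ for the kernel $K_r$. By (b) the same holds for $K_L$. This proves (15) for radii at least $\Lambda$. Smaller radii follow by comparison with $K=0$. ∎

In Secs. IV B–D the kernel is $K_L$, and $G,\chi$ stand for $G_L,\chi_L$. Note that $S_I\le C\min(|I|,L)^s$, and that $K_L(t)\ge c(1+|t|)^{-1-s}$ for $|t|\le cL$.

### B. Walks as obstacles

We now show that deleting a walk can reduce the susceptibility at another point by a definite fraction. This requires control of the size of clusters.

**Lemma 3.** *Let $r\ge1$.*

*(i) For $|z|\ge2r$ and any interval $I$,*

$$\int_Idb\,W^{zb}[Q\cap B_r\ne\emptyset]\le C(r/|z|)^{1-s}S_I.$$

*(ii) For replicas on $\mathbb R$ and $\mathbb R\setminus A$, with $A\subset B_r$ compact and $R/r$ large,*

$$\iint_{B_r^2}da\,db\,W^{ab}[Q\not\subset B_R]\le C(r/R)^{c}\,r^{1+s}.$$

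*Proof.* (i) Use (13). Links with $|y-z|<|z|/4$ have $y$-density at most $Cr|z|^{-1-s}$, and contribute at most $CS_Ir/|z|$. For the others, $G(z,x)+G(z,y)\le C|z|^{s-1}$, and the mass is at most $Cr^{1-s}$.

(ii) For $r\le r_1\le r_2/2$, the configurations with a bridge from $B_{r_1}$ to $B_{r_2}^c$ weigh at most

$$\int_{B_{r_1}}dx\int_{B_{r_2}^c}dy\,K(x-y)\,[\langle\sigma_a\sigma_b\sigma_x\sigma_y\rangle+G(a,b)G(x,y)].$$

By the Wick bound and Lemma 1, the integral of this over $a,b$ is at most $Cr^{1+s}r_1/r_2$. Put $m=r^{1/4}R^{3/4}$. We may thus discard configurations with a bridge from $B_r$ to $B_m^c$, or from $B_{2m}$ to $B_R^c$.

In the remaining configurations with $Q\not\subset B_R$, an open path in $B_R\setminus B_r$ joins a link of $B_r$ to a link of $B_R$. The first link lies in $B_m$ and the second lies outside $B_{2m}$. Delete these links if they are bridges, and switch along the path, which avoids $A$. Each replica then has one source on each link.

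Call these sources $i,i'$ on the inner link and $o,o'$ on the outer one. Each of the at most four assignments of links to replicas weighs at most

$$\langle\sigma_a\sigma_b\sigma_i\sigma_o\rangle G(i',o')\le Cm^{2s-2}[G(a,b)+G(a,i)+G(b,i)].$$

Integration over $a,b$ and both links gives $Cr^{1+s}(rR/m^2)^{1-s}=Cr^{1+s}(r/R)^{(1-s)/2}$. ∎

For $A\subset B_r$, define a confined version of (11):

$$\operatorname{cap}_r(A)=\iint da\,db\,W^{ab}[Q\subset B_r,\ \text{every open path from $a$ to $b$ meets }A].$$

It is at most $Cr^{1+s}$. Call $A$ *thick in $B_r$* if $\operatorname{cap}_r(A)\ge c_0r^{1+s}$, and likewise for translates of $B_r$.

**Lemma 4.** *If $c_0$ is small and $r_0$ is large, then for $r_0\le r\le L$ the walks thick in $B_r$ have total $\rho$-weight at least $cr^{1+s}$, both endpoints being integrated.*

*Proof.* Let $r=\Lambda\Lambda'd$. Subtract the Wick sum from (4), use the symmetry of the integration region, and apply (15):

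$$\int_{B_d^4}dz\,dz'da\,db\sum_{\pi:z\to z'}\rho(\pi)\,[G(a,b)-G_{\mathbb R\setminus\pi}(a,b)]=\frac13\int_{B_d^4}|U_4|\ge cd^{2+2s}.$$

Both the total weight of these walks and the integral of the bracket over $a,b$ are at most $Cd^{1+s}$.

By Lemma 3(ii) with $A=\emptyset$, restricting to $\pi\subset B_{\Lambda d}$ loses at most a quarter of the lower bound if $\Lambda$ is large. Next express the bracket by (11). By Lemma 3(ii) with $A=\pi$, restricting to $Q\subset B_r$ loses at most another quarter if $\Lambda'$ is large.

Hence $\sum\rho(\pi)\operatorname{cap}_r(\pi)\ge cr^{2+2s}$, over a family of walks of total weight at most $Cr^{1+s}$. The bound $\operatorname{cap}_r\le Cr^{1+s}$ now gives the claim. ∎

**Lemma 5.** *Let $1\le\ell\le cL$, $|y|<\ell/4$ and $D\supset B_{3\ell}^c$. If $A$ is thick in an interval $B_r(z_0)\subset D\cap(B_{3\ell}\setminus B_{\ell/2})$, then*

$$\chi_{D\setminus A}(y)\le[1-c(r/\ell)^{1+s}]\,\chi_D(y).$$

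*Proof.* We construct configurations contributing to (11), with sources $y,b$, from three pieces.

1. A cluster $Q'$ that avoids $B_{3\ell}$ and has sources $z,b$, where $\Lambda\ell<|z|<2\Lambda\ell$. For a large fixed $\Lambda$, Lemma 3(i) shows that its weight, integrated over $b$, is at least $\chi/2$.
2. A cluster $Q\subset B_r(z_0)$ with sources $a,a'$, counted in $\operatorname{cap}_r(A)$.
3. Any pair of replicas off $Q\cup Q'$, with sources $y,v$ in the first, where $v\in D\cap B_{\ell/2}$.

Join them by the bridges $\{v,a\}$ and $\{a',z\}$ in the first replica. Every open path from $y$ to $b$ must cross $Q$ from $a$ to $a'$, and therefore meets $A$.

The construction is injective. The piece $Q'$ is recovered as the cluster of $b$ for paths outside $B_{3\ell}$. The only bridge leaving it identifies $a'$. The cluster of $a'$ for paths inside $B_r(z_0)$ is $Q$, and the other bridge leaving $Q$ is $\{a,v\}$.

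By (a), the partition-function ratios for deleting $Q\cup Q'$ are at least the products of the ratios (10) for $Q$ and $Q'$ separately in $\mathbb R$. The third piece contributes at least $G_{D\cap B_{\ell/2}}(y,v)$. Therefore

$$\chi_D(y)-\chi_{D\setminus A}(y)\ge c\,\ell\chi\cdot\ell^{-2-2s}\cdot r^{1+s}\cdot\chi_{D\cap B_{\ell/2}}(y).$$

On the other hand, (9) and (5) give $\chi_D(y)\le C\ell^{-s}\chi\,\chi_{D\cap B_{\ell/2}}(y)$. Combining the two bounds proves the lemma. ∎

### C. High moments of the avoidance factor

Let $D_0$ be $\mathbb R$ or $\mathbb R\setminus\{0\}$. Consider walks from $0$, or from $0^\pm$ in the second case. For a point $y$, define

$$u(\pi)=\chi_{D_0\setminus\pi}(y)/\chi\in[0,1].$$

This factor decreases as the walk is extended. The walks have total weight at most $CL^s$. We show that a high power of $u$ removes almost all of this growth.

**Lemma 6.** *For every $\varepsilon>0$ there are $p\ge3$ and $C$ such that, for all $y$,*

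$$\sum_\pi\rho_{D_0}(\pi)\,u(\pi)^p\le C(1+|y|)^sL^\varepsilon.$$

*Proof.* Put $X(\ell)=\sum_{\pi\subset B_\ell}\rho_{D_0}u^p$, and let $4|y|<\ell\le cL$. To estimate $X(2\ell)$, split each walk at its first exit from $B_q$, where $q\in(\ell/2,\ell)$. Let $\pi$ be the initial part, $w$ the landing point, and $D=D_0\setminus\pi$.

Fix $\eta\in(0,1)$ and an integer $N$. Suppose first that $q+\eta\ell\le|w|\le2\ell$, so that $B_{\eta\ell}(w)\subset D\cap(B_{3\ell}\setminus B_{\ell/2})$. Call a continuation $\pi'$ from $w$ *thin* if

$$\chi_{D\setminus\pi'}(y)>(1-\theta)\chi_D(y).$$

Initial parts of thin walks are thin. We claim that, for some $\theta=\theta(\eta,N)>0$ and all $\ell\ge\ell_0(\eta,N)$,

$$\sum_{\pi'\subset B_{2\ell},\ \rm thin}\rho_D(\pi')\le C\ell^s/N,\tag{17}$$

with $C$ independent of $\eta$ and $N$.

Take $r_j=\eta\ell(4\Lambda)^{-j}$ for $j=1,\dots,N$, where $\Lambda\ge8$ is a large constant and $\ell_0$ ensures $r_N\ge r_0$. Let $T_j$ be the weight of the thin walks contained in $B_{r_j}(w)$. Extend each of them in three steps, bounding weights from below by (5).

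1. Jump into $B_{r_j}(w+3r_j)$ and perform a walk thick in that interval. By Lemma 4, the weight is at least $cr_j^{-1-s}r_j^{1+s}=c$.
2. Jump to a point $z$ with $\Lambda r_j<|z-w|<2\Lambda r_j$. The weight is at least $cr_j^{-s}$.
3. Perform any walk in $B_{\eta\ell/2}(z)\setminus B_{4r_j}(w)$. By (9) with $F=1$ and $D=I=\mathbb R$, the walks in $B_{\eta\ell/2}(z)$ weigh at least $c(\eta\ell)^s$. By Lemma 3(i), those meeting $B_{4r_j}(w)$ weigh at most $C\Lambda^{s-1}(\eta\ell)^s$. For large $\Lambda$, a weight $c(\eta\ell)^s$ remains.

Choose $\theta=c(r_N/\ell)^{1+s}$, which depends only on $\eta$ and $N$. By Lemma 5 and (a), the walk is no longer thin after step 1.

For a given $j$, the pieces are recovered from the successive exits from $B_{r_j}(w)$ and $B_{r_j}(w+3r_j)$. Different $j$ produce different walks. Indeed, a walk produced at index $j$ is still thin when it first leaves $B_{r_j}(w)$, whereas one produced at a larger index is not.

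All the extended walks lie in $B_{\eta\ell}(w)$, so their total weight is at most $C(\eta\ell)^s$. It follows that

$$\sum_{j=1}^Nr_j^{-s}T_j\le C.$$

Some $j$ therefore has $T_j\le Cr_j^s/N$. Apply (9) around $w$ at this radius, with $F$ the indicator of thinness. This proves (17).

Continuations that are not thin weigh at most $C\ell^s$ in total, and multiply $u^p$ by at most $(1-\theta)^p$. For $|w|<q+\eta\ell$ we use only the bound $C\ell^s$. Averaging over $q$ with (8) gives

$$X(2\ell)\le X(\ell)\Big\{1+C\big[\eta^{1-s}+\ell^{s-1}+N^{-1}+(1-\theta)^p\big]\Big\}.$$

Choose $\eta$ small and $N$ large, and then $p$ and $\ell_0$ large, so that the braces are at most $2^\varepsilon$. Iterate from $\ell=\ell_0+5|y|$, where $X(\ell)\le C\ell^s$, up to a radius of order $L$. One more use of (9) removes the restriction on the walk at the cost of a constant. If the starting radius already exceeds $cL$, the lemma follows from $\chi\le CL^s$. ∎

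### D. Response to the coupling

We now relate the moments of $u$ to thermodynamic quantities. Consider ordered pairs $e=(x,y)$ of two kinds, with a measure $\mu$ and a domain $D_e$.

- *Bridges* have $d\mu=K_L(x-y)\,dx\,dy$ and $D_e=\mathbb R$.
- *Cuts* $(t^\pm,t^\mp)$ have $d\mu=2\Delta(Z_{\mathbb R\setminus t}/Z)^2dt$ and $D_e=\mathbb R\setminus\{t\}$.

Per unit length in the position of $e$, define

$$\Phi_n=\int d\mu(e)\int da\;W_{D_e}^{xa}\Big[\big(\chi_{D_e\setminus Q}(y)/\chi\big)^n\Big].$$

**Lemma 7.**

$$(\alpha\partial_\alpha-2\Delta\partial_\Delta)\ln\chi=\Phi_1,\qquad V_L\le2\chi^3(1+\Phi_2).$$

*Proof.* Both relations adapt random-current arguments of Refs. [10,11,14,26].

By switching, the covariance $\langle\sigma_a\sigma_b;\sigma_x\sigma_y\rangle_D$ is the weight of configurations with all four sources in the first replica and no open path from $a$ to $b$. Conditioning on the cluster of $a$ gives

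$$\langle\sigma_a\sigma_b;\sigma_x\sigma_y\rangle_D=W_D^{xa}[G_{D\setminus Q}(y,b)]+W_D^{ya}[G_{D\setminus Q}(x,b)].\tag{18}$$

Now $\alpha\partial_\alpha G(a,b)=\frac12\iint K_L(x-y)\langle\sigma_a\sigma_b;\sigma_x\sigma_y\rangle$, which yields the bridge part of $\Phi_1$.

The configurations that are even at $t$ are exactly those of $\mathbb R\setminus\{t\}$. Differentiating the weight of the odd intervals therefore gives

$$-\partial_\Delta G(a,b)=\int dt\,\frac{Z_{\mathbb R\setminus t}}Z\,[G-G_{\mathbb R\setminus t}](a,b)=\int dt\,\Big(\frac{Z_{\mathbb R\setminus t}}Z\Big)^2\langle\sigma_a\sigma_b;\sigma_{t^-}\sigma_{t^+}\rangle_{\mathbb R\setminus t}.$$

The last step uses the fact that rejoining the line at $t$ inserts the factor $1+\sigma_{t^-}\sigma_{t^+}$. With (18), this yields the cut part of $\Phi_1$.

For the second relation, switching gives

$$|U_4(a,b,a',b')|=2W^{ab}[G(a',b')-G_{\mathbb R\setminus Q}(a',b')].$$

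By (12), the case $a'\in Q$ contributes $2\chi^3$ to $V_L$. Otherwise, (5) bounds the bracket by the weight of the walks from $a'$ to $b'$ that meet $Q$. Split such a walk at its first entrance into $Q$, from $x$ to $y$. Its two parts weigh at most $G_{\mathbb R\setminus Q}(a',x)$ and $G(y,b')$.

The entrance is either a jump or a crossing of a cut bounding $Q$. Specifying a cut at $t$ has density $2\Delta(Z_{\mathbb R\setminus t}/Z)^2$ and leaves two replicas on $\mathbb R\setminus\{t\}$. The entrances are thus integrated against $\mu$. Finally,

$$W_{D_e}^{ab}\big[\mathbf 1_{y\in Q}\,G_{D_e\setminus Q}(a',x)\big]=W_{D_e}^{xa'}\big[G_{D_e\setminus Q}(a,y)\,G_{D_e\setminus Q}(y,b)\big].$$

Both sides count two disjoint clusters, one containing $a,b,y$ and the other $a',x$. The right side conditions on the second cluster and uses (12). Multiplying by $2G(y,b')$ and integrating gives $2\chi^3\Phi_2$. ∎

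The trivial bound $\Phi_2\le\Phi_1$ would give only $\beta\le1/2$. Lemma 6 improves on it.

The cluster $Q$ contains the walk from $x$, so its avoidance factor is at most that of the walk. Take $\varepsilon=(1-s)/4$ in Lemma 6, and use $\int K_L(y)(1+|y|)^sdy\le C\ln L$. Together with Lemmas 1, 2 and 7, this gives

$$\Phi_0\le CL^s,\qquad\Phi_2\ge cL^{1-s},\qquad\Phi_p\le CL^{(1-s)/2}.$$

Hölder's inequality gives $\Phi_2^{p-1}\le\Phi_1^{p-2}\Phi_p$ and $\Phi_1^p\le\Phi_0^{p-1}\Phi_p$. Hence, whenever (14) holds with $L$ large,

$$cL^{y_-}\le(\alpha\partial_\alpha-2\Delta\partial_\Delta)\ln\chi_L\le CL^{y_+},\tag{19}$$

where

$$y_-=(1-s)\frac{2p-3}{2p-4}>1-s,\qquad y_+=s-\frac{3s-1}{2p}<s.$$

### E. Magnetization and susceptibility

We return to the untruncated model and prove the theorem. By (3) and $\chi(\alpha_c)=\infty$, we may fix $a_0$ so small that $\chi_L(\alpha_c)\ge2a_0L^s$ for all $L\ge1$.

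*Magnetization.* Follow the curve $(\alpha_ce^{t},\Delta e^{-2t})$ for $0\le t\le\tau$, with $\tau$ small. Along it $\chi=\infty$ and $M$ is nondecreasing. Let $M_\tau$ be the final value of $M$.

If $M_\tau^2\le a_0L^{s-1}$, then (14) holds on the whole curve. By Lemma 1, $\ln\chi_L$ changes along it by at most a constant. So (19) forces $\tau L^{y_-}\le C_1$, with $C_1$ independent of $\tau$ and $L$. The choice $L=(2C_1/\tau)^{1/y_-}$ violates this. Therefore

$$M_\tau^2>a_0L^{s-1}=c\,\tau^{(1-s)/y_-}.$$

Now rescale time by $\lambda=e^{2\tau}$. This leaves $M$ unchanged, restores the tunneling amplitude to $\Delta$, and replaces $K(t)$ by $\lambda^2K(\lambda t)\le\lambda^2K(t)$. By (a), $M_\tau\le M(\alpha_ce^{5\tau},\Delta)$. Thus

$$M(\alpha)\ge c\,(\alpha-\alpha_c)^{(p-2)/(2p-3)},\qquad\frac{p-2}{2p-3}<\frac12.$$

In particular, $\alpha_c$ is also the threshold for magnetization.

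*Susceptibility.* For $\alpha$ slightly below $\alpha_c$, define the large number $L$ by $\chi(\alpha)=a_0L^s$. Then (14) holds on $[\alpha,\alpha_c)$. Over this interval $\chi_L$ grows from at most $a_0L^s$ to at least $2a_0L^s$. Since $\partial_\Delta\chi_L\le0$, (19) gives $\ln2\le C(\alpha_c-\alpha)L^{y_+}$. Thus

$$\chi(\alpha)\ge c\,(\alpha_c-\alpha)^{-s/y_+},\qquad s/y_+>1.$$

This proves (1). ∎

The theorem shows that $M/(\alpha-\alpha_c)^{1/2}$ diverges at least as a power at the transition. This covers $s=0.75$ and $\Delta=0.1$, the parameters of Ref. [6]. The exponent fitted there is therefore not the asymptotic exponent of the Hamiltonian, and gives no evidence against the quantum-to-classical correspondence. The squeezed-polaron value of $\beta$ [8] is excluded as well.

In scaling language, (19) places the thermal exponent $1/\nu$ strictly between $1-s$ and $s$. The upper value is the Gaussian one. The lower value belongs to the spherical model, which is not mean-field for $s>1/2$ and yet has $\beta=1/2$. This is why the failure of Gaussian scaling in Lemma 2 does not by itself decide the question, and Lemma 6 is needed.

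## V. Conclusion

We have proved that the sub-Ohmic spin-boson transition violates the mean-field laws for both the magnetization and the susceptibility by a power. This holds for every $1/2<s<1$ and every tunneling amplitude. The mechanism is that walks in the imaginary-time expansion obstruct one another at every scale.

The bounds do not assume that the exponents exist. Whenever they do exist, $\beta<1/2$ and $\gamma>1$. The gain $\kappa$ may depend on $s$ and $\Delta$, and we have not evaluated it. The argument does not determine the exact exponents or prove that they equal those of the lattice Ising chain.
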